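# Localization Lengths and Large Deviations for Critical Power-Law Random Band Matrices of Fixed Bandwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N\times N$ complex Gaussian band matrices with variances of order $W(W+|x-y|)^{-2}$, the critical case of the power-law ensemble. Fan, Yang and Yin proved delocalization for $W\ge N^\varepsilon$. We remove this growth condition. For every fixed $W\ge1$, all eigenvectors in any bounded energy interval have localization length at least $N\exp(-C\sqrt{\log N})$, with high probability. For large fixed $W$ and any $\tau\in(0,1)$, the probability that some bulk eigenvector has $\|\psi\|_\infty^2\ge N^{-1+\tau}$ is at most $N^{-(1-o(1))\mathcal I}$, where $\mathcal I$ is an explicit multiple of $W\tau\tan(\pi\tau/2)$. In particular, the parabolic multifractal spectrum predicted by Mirlin and Evers does not persist to moments of order $W$.

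## 1. Introduction

Random band matrices are a standard testing ground for the Anderson transition. For short-range profiles in one dimension, the transition at $W\approx\sqrt N$ was established in [YY, ER, Dr]. In higher dimensions, delocalization is known for $W\ge N^\varepsilon$ [D2, D3], and in dimension two for $W\ge(\log N)^{1+\varepsilon}$ [LY]. For recent progress on the Anderson model in dimensions $d\ge3$, see [OA, YaY].

The power-law ensemble of [MF] has variances proportional to $(1+|x-y|/W)^{-1-\alpha}$. Its transition is predicted at $\alpha=1$, where each fixed $W$ should give a critical system with multifractal eigenvectors. The closest rigorous work is that of Fan, Yang and Yin [FYY, Theorem 2.6]. At $\alpha=1$, they assume $W\ge N^\varepsilon$ and certain bounds on the resolvent of the variance matrix. They prove that, for all $\tau,D>0$, with probability at least $1-N^{-D}$ every bulk eigenvector satisfies
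$$\|\psi\|_\infty^2\le N^{-1+\tau},\qquad \ell(\psi)\ge N^{1-\tau},\tag{1.1}$$
where $\ell$ is the localization length. Their growth condition excludes the fixed-bandwidth ensemble to which the multifractal predictions refer.

### 1.1. Overview of the main results

Theorem 2.2 proves a stronger form of the second bound in (1.1) at every fixed bandwidth, without restriction to the bulk. Theorem 2.3 proves the first bound once $W$ exceeds a constant, with an explicit large deviation rate for the whole range $0<\tau<1$.

This rate is the action of the profile $-\tau\log|x|$ in the hyperbolic sigma model, as the optimal fluctuation method of [MK, FE] would suggest. We therefore expect it to be sharp. We prove only upper bounds on probabilities, and only for $\alpha=1$.

### 1.2. New ideas

We study a Gaussian vector with covariance $\operatorname{Im}G$. As in a Kac–Rice formula, its density is a determinant times a factor that can be averaged explicitly over the long bonds. An inequality for determinants shows that the short bonds can only make a non-flat profile less likely. Thus no information on quantum diffusion is needed.

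The remaining input is the local density of states in windows containing a bounded number of eigenvalues, under strongly tilted measures. We obtain it by combining Wegner's spectral averaging [We] with rank bounds, a pairing also used in [CGK]. For Theorem 2.3 we refine this with a one-sided inequality for the derivative of a local trace, derived from the usual subordination equation [PS]. Unrevealed bonds are replaced by their self-energy, as in the characteristic flows of [SW, YY, FYY].

**Organization.** Section 2 states the results and Section 3 collects the tools. Section 4 proves Theorem 2.2. Sections 5 and 6 prove Theorem 2.3.

**Notation.** We write $|x|$ for the distance to $0$ in $\mathbb Z_N$, and identify functions on $\mathbb Z_N$ with diagonal matrices. Constants $c,C>0$ may change from line to line and never depend on $N$. They depend on $W$ only where this is stated.

## 2. The model and main results

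**Definition 2.1.** Let $1\le W\le N/2$. The Hermitian matrix $H$ is indexed by $\mathbb Z_N$. Its entries are centered Gaussian and independent up to symmetry, real on the diagonal and circularly symmetric off it. The variances $S_{xy}=\mathbb E|H_{xy}|^2$ depend only on $|x-y|$ and satisfy
$$\sum_yS_{xy}=1,\qquad C_0^{-1}\le \frac{(W+|x-y|)^2}{W}\,S_{xy}\le C_0 .$$

Let $(\lambda_k,\psi_k)$ be the normalized eigenpairs of $H$. As in [FYY], $\ell(\psi)$ is the smallest radius of a ball carrying half of $\|\psi\|^2$.

**Theorem 2.2 (Localization length).** Let $E_0>0$. There are $c,C>0$, depending only on $C_0$, $E_0$ and an upper bound for $W$, such that for $0\le n\le\log N$,
$$\mathbb P\big(\exists k:\ |\lambda_k|\le E_0,\ \ell(\psi_k)\le Ne^{-n}\big)\le N^Ce^{-cn^2}.$$
In particular, with probability at least $1-N^{-D}$, all these eigenvectors satisfy $\ell(\psi_k)\ge N\exp(-C_D\sqrt{\log N})$.

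For $N\ge 4W^2$, define
$$\mathfrak b=\min_{|x|\ge W^2}|x|^2S_{0x}\asymp W,\qquad \mathcal I_E(\tau)=\frac\pi2(4-E^2)\,\mathfrak b\,\tau\tan\frac{\pi\tau}2 .$$

**Theorem 2.3 (Supremum norm).** Fix $E_0\in(0,2)$ and $\tau,\varepsilon\in(0,1)$. There is $C=C(C_0,E_0,\tau,\varepsilon)$ such that, for $W\ge C$ and $N\ge W^C$,
$$\mathbb P\big(\exists k:\ |\lambda_k|\le E_0,\ \|\psi_k\|_\infty^2\ge N^{-1+\tau}\big)\le N^{-(1-\varepsilon)\mathcal I_{E_0}(\tau)} .$$

**Remark 2.4.** The range $N\le W^C$ is covered by [FYY] for profiles that also satisfy their Assumption 1, such as the periodized Cauchy profile. For these profiles, the second bound in (1.1) now holds for every $1\le W\le N/2$. The first holds for every $W\ge W_0(\tau,D,E_0)$.

**Remark 2.5.** Let $q$ be a fixed positive multiple of $W$. Applying Theorem 2.3 on a finite grid of values of $\tau$ gives
$$\mathbb E\sum_{|\lambda_k|\le E_0}\|\psi_k\|_{2q}^{2q}\le N^{-(1-\varepsilon)T(q)},\qquad T(q)=\min_{0\le\tau<1}\big[q(1-\tau)+\mathcal I_{E_0}(\tau)\big].$$
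For the profile of Mirlin and Evers, $\mathfrak b\sim W/\pi$, so $\mathcal I_0(\tau)\sim2W\tau\tan(\pi\tau/2)$. Their spectrum [ME, (23)–(24)] corresponds to the rate $\pi W\tau^2$, and they predict that it holds up to a termination point at $q\approx2\pi W$.

The two rates agree as $\tau\to0$. Since $\tan x>x$, taking $E_0$ small shows that the true decay exponent exceeds the parabolic one by an amount of order $W$. Moreover $T(q)/W\to\infty$ as $q/W\to\infty$, so the exponent does not saturate at any $q\asymp W$.

## 3. Notation and tools

### 3.1. Resolvents and tilted measures

Let $\tilde H$ be a Gaussian matrix like $H$, with variances $cS\le\tilde S\le S$ that need not be translation invariant. A *potential* is a function $z:\mathbb Z_N\to\mathbb C_+$. Put $G=(\tilde H-z)^{-1}$ and $g_B=|B|^{-1}\operatorname{Tr}1_BG$.

Ward's identity reads $\operatorname{Im}G=G(\operatorname{Im}z)G^*=G^*(\operatorname{Im}z)G$. For diagonal $\chi\ge0$ it gives the Harnack inequality
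$$|\mathrm d\operatorname{Tr}\chi G|\le\max_a\frac{|\mathrm dz_a|}{\operatorname{Im}z_a}\,\operatorname{Im}\operatorname{Tr}\chi G.\tag{3.1}$$
Also, $|\det(\tilde H-z)|$ increases with each $\operatorname{Im}z_a$.

A positive function $\Psi$ of the matrix has *sensitivity* $\kappa$ if $|\partial_{ab}\log\Psi|\le\sqrt{\kappa_a\kappa_b}$. Here $\kappa$ is a bounded random vector. Sensitivities add under products. By Ward's identity, $(\operatorname{Im}\operatorname{Tr}\chi G)^k$ has a sensitivity with
$$\sum_a\kappa_a\operatorname{Im}z_a=|k|,\tag{3.2}$$
namely $\kappa_a\propto\sum_x\chi_x(|G_{xa}|^2+|G_{ax}|^2)$. We write $\mathbb P_\Psi$ and $\mathbb E_\Psi$ for the law weighted by $\Psi/\mathbb E\Psi$.

We use Gaussian concentration, the Poincaré inequality, and Pisier's inequality $\|f-\mathbb Ef\|_p\le C\sqrt p\,\|\nabla f\|_p$ for $p\ge1$ [Pi].

Let $h$ be a centered Gaussian variable with density $\varrho$ and distribution function $\Phi$. Then $F(h)-\mathbb EF=\int F'(s)(\Phi(s)-1_{s>h})\,\mathrm ds$, and $\varrho(h)|\Phi(s)-1_{s>h}|\le\varrho(s)$. Hence, for $f\ge0$,
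$$|\mathbb E[fF]-\mathbb Ef\,\mathbb EF|\le\mathbb E|F'|\int f .\tag{3.3}$$
Since $\int\operatorname{Im}G_{aa}\,\mathrm d\tilde H_{aa}=\pi$, it follows that
$$\mathbb E_\Psi\operatorname{Im}G_{aa}\le C\sqrt W+\pi\mathbb E_\Psi\kappa_a.\tag{3.4}$$

Suppose that $0\le\chi\le\operatorname{Im}z$ and $\sum_a\chi_a\kappa_a\le q$. Put $X=\operatorname{Im}\operatorname{Tr}\chi G$ and $t_0=\sqrt W\operatorname{Tr}\chi+q$. Applying (3.4) to $\Psi X^k$ gives
$$\mathbb E_\Psi X^{k+1}\le C(t_0+k)\,\mathbb E_\Psi X^k,\qquad \mathbb P_\Psi(X\ge t)\le2e^{-ct}\quad(t\ge Ct_0).\tag{3.5}$$

### 3.2. Decoupling an interval

Let $g_B^\circ$ be the normalized trace of the inverse of $(\tilde H-z)|_{B\times B}$.

**Lemma 3.1.** If $B$ is an interval of length $l\in[CW^{12},N/2]$, then
$$|\mathbb E_\Psi\operatorname{Im}g_B-\mathbb E\operatorname{Im}g_B^\circ|\le l^{-1/4}+l^3\sum_b(1+d(b,B))^{-3/2}\,\mathbb E_\Psi\kappa_b .$$

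*Proof.* Normalize $\mathbb E\Psi=1$. Put $s_b=1$ on $B$ and $s_b=\sum_{a\in B}S_{ab}$ elsewhere. At distance $d$ from $B$ we have $s_b\le C\min(1,W/d,Wl/d^2)$. Thus $\sum_{b\notin B}s_b\log(e/s_b)\le CW\log^2l$. It suffices to obtain the error
$$CW^{5/2}l^{-1/2}\log^4l+Cl\sum_bs_b^{3/4}\,\mathbb E_\Psi\kappa_b .$$

*Step 1: averaging the weight.* Let $\sigma^{-2}=\sum_{a\in B}\tilde S_{aa}^{-1}\le CWl$ and $h=\sigma^2\sum_{a\in B}\tilde H_{aa}/\tilde S_{aa}$. Then $h$ has variance $\sigma^2$ and is independent of $\tilde H-h1_B$. The Schur complement formula gives $\int\operatorname{Im}g_B\,\mathrm dh=\pi$.

By (3.3), we may replace $\operatorname{Im}g_B$ by its average over $h$, at a cost of $\pi\sum_{a\in B}\mathbb E_\Psi\kappa_a$. That average is at most $Cl$. Let $\mathbb E_B$ average over all entries in the rows of $B$. Pisier's inequality with $p=1$ gives $\mathbb E|\Psi-\mathbb E_B\Psi|\le C\sum_bs_b\mathbb E_\Psi\kappa_b$. It therefore remains to bound
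$$\mathbb E_\Psi\big|\mathbb E_B\operatorname{Im}(g_B-g_B^\circ)\big|.$$

*Step 2: the spectral shift.* For real $t$, decompose along $B\cup B^c$:
$$\tilde H-\operatorname{Re}z-t\operatorname{Im}z=\begin{pmatrix}A_1&T\\T^*&A_2\end{pmatrix}.$$
Let $\xi(t)$ be the change in the number $n_-$ of negative eigenvalues caused by $T$. Let $\Xi$ be the average of $\xi(t)$ over a standard Cauchy variable $t$. Then $|\Xi|\le l$.

The Poisson formula for $\operatorname{Im}\log\det$ gives $l\operatorname{Im}(g_B-g_B^\circ)=-\pi\partial_h\Xi$. Integrating by parts and splitting at $|h|=\sigma\log l$, we obtain
$$|\mathbb E_B\operatorname{Im}(g_B-g_B^\circ)|\le C\sqrt{W/l}\,\big(1+\log l\cdot\mathbb E_B|\Xi|\big).\tag{3.6}$$

*Step 3: counting eigenvalues.* Put $Z=s^{-1/2}A_2s^{-1/2}$, $T_1=Ts^{-1/2}$ and $F_R(x)=\min(R,1/|x|)$. Then
$$\xi=n_-(A_1-T_1Z^{-1}T_1^*)-n_-(A_1).$$
Delete the eigenvalues of $Z^{-1}$ of modulus above $1$. This change has rank at most $\operatorname{Tr}F_1(Z)$. The remaining perturbation lies between $\pm P$, where $P=T_1F_1(Z)T_1^*$.

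Next move the eigenvalues of $A_1$ in $(-1/l,1/l)$ to $\pm1/l$, keeping their signs. After conjugation by $F_l(A_1)^{1/2}$, the modified $A_1$ has eigenvalues $\pm1$. The min–max principle gives
$$|\xi|\le\operatorname{Tr}F_1(Z)+l^{-1}\operatorname{Tr}F_l(A_1)+\operatorname{Tr}PF_l(A_1).$$

Recall the spectral averaging identity $\int f(Z+ue_be_b^*)_{bb}\,\mathrm du=\int f$. We combine it with (3.3) and the bound $F_R\le s_b+F_R1_{|x|\le1/s_b}$. For $R\ge1$ this gives
$$\mathbb E_\Psi F_R(Z)_{bb}\le Cs_b\log(eR/s_b)\,\big(\sqrt W+\mathbb E_\Psi\kappa_b\big).\tag{3.7}$$
Likewise $\mathbb EF_l(A_1)_{aa}\le C\sqrt W\log l$. Since $T,A_1,A_2$ are independent,
$$\mathbb E_B|\xi|\le C\sqrt W\log l\,\big(1+\operatorname{Tr}F_1(Z)\big).$$
Inserting this and (3.7) into (3.6) finishes the proof. ∎

**Lemma 3.2.** If $|z|\le C_1$ on $B$, then $\mathbb E\operatorname{Im}g_B^\circ\ge c_1>0$, where $c_1$ depends on $C_1$ and $W$ but not on $B$.

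*Proof.* Fix $a\in B$, and use the notation above for the splitting $\{a\}\cup(B\setminus\{a\})$. By the Schur and Poisson formulas, the mean imaginary part of the $(a,a)$ entry of the inverse is the Cauchy average of
$$\pi\,\mathbb E\,\varrho\big(\operatorname{Re}z_a+t\operatorname{Im}z_a+T_1Z^{-1}T_1^*\big),$$
where $\varrho$ is the density of $\tilde H_{aa}$. By (3.7), $\mathbb P(\operatorname{Tr}|Z|^{-1}\ge R)\le C_W\log(eR)/R$. Hence $T_1Z^{-1}T_1^*$ is uniformly tight. Since $\varrho$ is positive, the range $|t|\le1$ gives the claim. ∎

### 3.3. Three determinant inequalities

For Hermitian $\mathsf A$ and positive diagonal $\mathsf D,\mathsf Q$, put
$$\Theta_{\mathsf D}(\phi)=\frac{e^{-\phi^*\mathsf D^{-1}\phi}}{\det\pi\mathsf D},\qquad \Sigma=(\mathsf A\mathsf D^{-1}\mathsf A+\mathsf Q)^{-1},\qquad \mathsf P=\frac{\det\mathsf D}{\det\Sigma}.$$
With $q!$ defined by the Gamma function, we have
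$$\int|\phi_0|^{2q}\,\Theta_{\mathsf D}(\mathsf A\phi)\,e^{-\phi^*\mathsf Q\phi}\,\mathrm d\phi=q!\,\Sigma_{00}^q/\mathsf P.\tag{3.8}$$
If $\mathsf D=\mathsf Q=\gamma$, then $\Sigma=\operatorname{Im}(\mathsf A-\mathrm i\gamma)^{-1}$ and $\mathsf P=|\det(\mathsf A-\mathrm i\gamma)|^2$.

Let $w_J\ge0$ be finitely many diagonal matrices, and write $x\cdot w=\sum_Jx_Jw_J$. Let
$$\Delta=\sum_Jw_J^{1/2}X_Jw_J^{1/2},$$
where the $X_J$ are independent GUE matrices with unit variances. Put $\mathcal Z=|\det(\mathsf A+\Delta-\mathrm i\gamma)|$. Let $\nu$ be the centered complex Gaussian law with covariance $\operatorname{Im}(\mathsf A+\Delta-\mathrm i\gamma)^{-1}$.

**Lemma 3.3.**

(a) $\mathsf P\ge|\det(\mathsf A-\mathrm i\sqrt{\mathsf D\mathsf Q})|^2$.

(b) Let $\mathsf D(\phi)=\gamma+\sum_J(\phi^*w_J\phi)w_J$ and $\Pi(\phi)=\prod_J(1+\|\gamma^{-1/2}w_J\phi\|^2)^{1/2}$. Let the $x_J$ be independent $N(0,\frac12)$ variables. For $O\ge0$,
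$$\mathbb E_\Delta[\mathcal Z^{-2}\nu(O)]\le\mathbb E_x\int O(\phi)\,\Pi(\phi)\,\Theta_{\mathsf D(\phi)}\big((\mathsf A+x\cdot w)\phi\big)\,e^{-\phi^*\gamma\phi}\,\mathrm d\phi .$$

(c) Let $p\ge2$ be an integer. Let the $\sqrt p\,\Gamma_J$ be the lengths of independent standard Gaussian vectors in $\mathbb R^{p^2+2}$. For every real vector $x$,
$$\mathbb E_\Delta\mathcal Z^p\le e^{p|x|^2/2}\,\mathbb E_\Gamma\big|\det(\mathsf A+x\cdot w-\mathrm i\gamma-\mathrm i\Gamma\cdot w)\big|^p .$$

*Proof.* (a) By the Cauchy–Binet formula,
$$\mathsf P=\sum_{|I|=|I'|}|\det\mathsf A_{II'}|^2\prod_{a\notin I}\mathsf Q_a\prod_{a\notin I'}\mathsf D_a .$$
Pair $(I,I')$ with $(I',I)$ and apply the arithmetic–geometric mean inequality.

(b) The density of $\nu$ is $\mathcal Z^2\Theta_\gamma((\mathsf A+\Delta)\phi)e^{-\phi^*\gamma\phi}$. The average of the middle factor is the density of $Y=\Delta\phi+\gamma^{1/2}\zeta$ at $-\mathsf A\phi$, where $\zeta$ is a standard complex Gaussian vector. If $x'$ is a copy of $x$, unitary invariance gives
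$$Y+\mathrm i(x'\cdot w)\phi\overset{d}=\mathsf D(\phi)^{1/2}\zeta+(x\cdot w)\phi .$$
Enlarging a Gaussian covariance increases the exponential factor in the density. Since $\operatorname{Cov}Y\ge\gamma/2$ on $\mathbb R^{2N}$, Hadamard's inequality bounds the ratio of the normalizations by $\Pi(\phi)$.

(c) By iteration we may assume that there is one block. Interpolate using
$$F=\big|\det\big(\mathsf A+\sqrt s\,\Delta+(1-s)xw-\mathrm i\gamma-\mathrm i\Gamma_sw\big)\big|^p,\qquad\Gamma_s=\sqrt{1-s}\,\Gamma.$$
Let $\mathcal G$ be the inverse of this matrix, multiplied by $w^{1/2}$ on both sides, and write $\operatorname{Tr}\mathcal G=a+\mathrm ib$. The heat equations for $\Delta$ and $\Gamma$ give
$$\frac{\mathrm d}{\mathrm ds}\mathbb EF=\mathbb E\,F\Big[-\frac p2(a^2-b^2)+\frac{p^2}2\|\operatorname{Re}\mathcal G\|_{\rm HS}^2-pxa-\frac12\Big(pb^2+\operatorname{Re}\operatorname{Tr}\mathcal G^2+\frac{(p^2+1)b}{\Gamma_s}\Big)\Big].$$
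Ward's identity gives $b\ge\Gamma_s\|\mathcal G\|_{\rm HS}^2$. The bracket is therefore at most $-\frac p2a^2-pxa\le\frac p2x^2$. ∎

## 4. Proof of Theorem 2.2

In this section constants may depend on $W$, and we may assume that $n$ is large. Put $r=Ne^{-n}$, $\eta=1/N$ and $w_a=\varepsilon_0r(r+|a|)^{-2}$. For small $\varepsilon_0$ we have $w_aw_b\le S_{ab}/2$. Hence $H=\tilde H+\Delta$, where $\Delta$ is a single block as in Section 3.3, independent of $\tilde H$.

Fix $|E|\le E_0$, and take $\mathsf A=\tilde H-E$ and $\gamma=\eta$. Define
$$\mathcal S=\big\{\phi:\ N\le\|\phi\|^2\le N^2,\ \ \|1_{|a|\le r}\phi\|\ge\|\phi\|/2\big\}.$$
We claim that
$$\mathbb E\,\nu(\mathcal S)\le N^Ce^{-cn^2}.\tag{4.1}$$

**Step 1: (4.1) implies the theorem.** Suppose that an eigenvector with $|\lambda_k-E|\le\eta$ has half its mass in $\{|a|\le r\}$. Suppose also that $\eta\operatorname{Tr}\operatorname{Im}(H-E-\mathrm i\eta)^{-1}\le t$. By (3.5), the latter fails with probability at most $2e^{-ct}$ when $t\ge C$.

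Under $\nu$, write $\phi=\xi\psi_k+\phi'$ with independent, orthogonal parts. Then $\mathbb E|\xi|^2\ge N/2$ and $\mathbb E\|\phi'\|^2\le Nt$. For $t=c'n^2$ with $c'$ small, the event
$$200Nt\le|\xi|^2\le400Nt,\qquad\|\phi'\|^2\le2Nt$$
lies in $\mathcal S$ and has $\nu$-probability at least $ce^{-400t}$. So (4.1) bounds the probability of such an eigenvector by $N^Ce^{-cn^2}$. A union bound over the centers and $O(N)$ energies gives the theorem.

**Step 2: reduction to a ratio of determinants.** On $\mathcal S$, the quantity $F=\phi^*w\phi$ satisfies $\|\phi\|^2\le CrF$, and $\Pi\le N^C$. Cover $\mathcal S$ by $N^C$ slabs $\bar F/(1+1/N)\le F\le\bar F$. On each slab, $\Theta_{\mathsf D(\phi)}\le e\,\Theta_{\eta+\bar Fw}$.

For $\Gamma,s\ge0$, take $\mathsf Q=\eta+(\Gamma^2w+s^2/r)/\bar F$. Then $\phi^*(\mathsf Q-\eta)\phi\le\Gamma^2+Cs^2$ on the slab. Lemma 3.3(a),(b) and (3.8) give
$$\mathbb E_\Delta[\mathcal Z^{-2}\nu(\mathcal S)]\le N^C\int e^{-x^2}\inf_{\Gamma,s}\frac{e^{\Gamma^2+Cs^2}}{Z(x,\Gamma,s)}\,\mathrm dx,$$
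where
$$Z(x,\Gamma,s)=\Big|\det\Big(\mathsf A+xw-\mathrm i\eta-\mathrm i\sqrt{\Gamma^2w^2+s^2w/r}\Big)\Big|^2 .$$

By Cauchy–Schwarz, $(\mathbb E_\Delta\nu(\mathcal S))^2\le\mathbb E_\Delta\mathcal Z^2\cdot\mathbb E_\Delta[\mathcal Z^{-2}\nu(\mathcal S)]$. The range $|x|>N^{3/4}$ contributes at most $e^{-N}$ in expectation, since $Z\ge\eta^{2N}$ and $\mathbb E\mathcal Z^2\le N^{CN}$. For each remaining $x$, use Lemma 3.3(c) with $p=2$ and the same $x$. This yields
$$(\mathbb E\nu(\mathcal S))^2\le e^{-N}+N^C\sup_{|x|\le N^{3/4}}\int_0^\infty\Gamma^5\,\mathbb EY\,\mathrm d\Gamma,$$
where
$$Y=\inf_{\Gamma',s}e^{\Gamma'^2-\Gamma^2+Cs^2}\frac{Z(x,\Gamma,0)}{Z(x,\Gamma',s)}\le1 .$$

**Step 3: the range $\Gamma\ge e^{n/2}$.** Take $\Gamma'=\Gamma/2$ and $s=0$. By (3.1), $Y\le e^{2X-3\Gamma^2/4}$, where
$$X=\operatorname{Im}\operatorname{Tr}\Gamma w\,(\mathsf A+xw-\mathrm i\eta-\mathrm i\Gamma w)^{-1}.$$
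Since $\operatorname{Tr}w\le C$, (3.5) gives $\mathbb EY\le Ce^{-c\Gamma^2}$.

**Step 4: the range $\Gamma\le e^{n/2}$.** Take $\Gamma'=\Gamma$ and $1\le s\le n$. Put $r'=re^{n/2}$ and $\chi_a=cs/(r'+|a|)$. For small $c$,
$$\sqrt{\Gamma^2w^2+s^2w/r}\ge\Gamma w+2\chi .$$
Monotonicity and (3.1) give $Y\le e^{Cs^2-X}$, where now
$$X=\operatorname{Im}\operatorname{Tr}\chi\,(\mathsf A+xw-\mathrm i\eta-\mathrm i\Gamma w-\mathrm i\chi)^{-1}.$$

On $\{|a|\ge r'\}$ the potential is bounded, and this set carries a fixed fraction of $\operatorname{Tr}\chi\asymp sn$. Fill it with disjoint intervals of a large constant length $l$, and apply Lemmas 3.1 and 3.2 with $\Psi=X^{-k}$. We have $\sum_a\chi_a(1+|a-b|)^{-3/2}\le C\chi_b$, and (3.2) gives $\sum_b\chi_b\kappa_b\le k$. Hence
$$\mathbb EX^{1-k}\ge(c\,sn-Cl^4k)\,\mathbb EX^{-k}.$$
Iterating up to $k=\lfloor c'sn\rfloor$ gives $\mathbb P(X\le c\,sn)\le2e^{-c\,sn}$. Thus $\mathbb EY\le2e^{-c\,sn}+e^{Cs^2-c\,sn}$. Taking $s$ to be a small multiple of $n$ proves (4.1). ∎

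## 5. A local law under large tilts

Fix $A\ge1$ and $E_0<2$. Let $|E|\le E_0$ and $m=(-E+\mathrm i\sqrt{4-E^2})/2$. Assume that $W$ is large and $W^C\le L\le N$, where $C=C(A,E_0,C_0)$ is large. We consider the following data:

- an interval $I\subset\{|a|\le L\}$ with $|I|\ge L/A$;
- a matrix $\tilde H$ with $S/A\le\tilde S\le S$ and $S-\tilde S\le1/L$;
- potentials $z,\hat z$ with imaginary parts at least $W/(A(L+|a|))$, and with $|z-E|\le AL^{-1/2}$;
- the weight $\Psi=\big(\operatorname{Im}(\tilde H+\hat H-\hat z)^{-1}_{00}\big)^q$, where $0\le q\le AW$ and $\hat H$ is Hermitian and independent of $\tilde H$.

Write $g(\zeta)$ for $g_I$ at the potential $z+\zeta1_I$. "With high probability" (w.h.p.) means with $\mathbb P_\Psi$-probability at least $1-W^{-D}$, for every fixed $D$ and large $W$.

**Proposition 5.1.** W.h.p., $|g(0)-m|\le W^{-1/100}$ and $\sup_{y\ge0}|g(\mathrm iy)|\le C$. Moreover, $\mathbb E_\Psi|g(0)|\le W^C$.

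We condition on $\hat H$ throughout the proof. Let $\Psi_y$ be the weight with $\hat z$ replaced by $\hat z+\mathrm iy1_I$. By (3.1),
$$\mathbb P_\Psi\le(1+Ly)^{2q}\,\mathbb P_{\Psi_y}.\tag{5.1}$$

### 5.1. Windows containing many eigenvalues

Let $\mu(\zeta)=\mathbb E(H-E-\zeta)^{-1}_{00}$. Let $\mu_l(\zeta)$ be the mean of $g_B^\circ$ for the matrix $H$, the potential $E+\zeta$, and $|B|=l$. Lemma 3.1 gives $|\operatorname{Im}(\mu-\mu_l)|\le l^{-1/4}$ on $\mathbb C_+$.

With $h,\sigma$ as in that lemma, a matrix $Y$ with $\operatorname{Im}Y<0$ satisfies
$$\mathbb E_h(h+Y)^{-1}=\mathrm i\int_0^\infty e^{-\mathrm itY-\sigma^2t^2/2}\,\mathrm dt .$$
This expression is $CWl$-Lipschitz in $Y$. We draw two consequences.

First, $|\mu_l'|\le CWl$. The gradient estimate for harmonic functions, with $l=\lceil y^{-1/2}\rceil$, gives
$$y|\mu'(\mathrm iy)|\le Cy^{1/8}\qquad(1/N\le y\le W^{-25}).\tag{5.2}$$
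Second, $H$ is distributed as $\tilde H$ plus an independent matrix with variances at most $1/L$. So for $B\subset I$, the mean of $g_B^\circ$ for $(\tilde H,z+\zeta1_I)$ is within $l^3L^{-1/2}$ of $\mu_l(\zeta)$.

**Lemma 5.2.** Let $W^C\le n_0\le L$. With $\mathbb P_\Psi$-probability at least $1-\exp(-n_0^{1/6})$,
$$|(g-\mu)(\mathrm iy)|+y|(g-\mu)'(\mathrm iy)|\le n_0^{-1/100}\qquad\text{for all }y\ge n_0/L .$$

*Proof.* For $y\ge L$ the claim is trivial. Otherwise, fix $\zeta$ with $|\zeta-\mathrm iy|\le y/2$. Put $n=\min(Ly,L)$ and $l=\lfloor n^{1/24}\rfloor$. Consider the weight $\Psi'=\Psi_y(\operatorname{Im}g(\zeta))^k$ with $|k|\le n^{1/4}$. By (3.2), its sensitivity satisfies
$$\sum_b\omega_b\kappa_b\le Cn^{1/4},\qquad\omega_b=y1_I(b)+(L+|b|)^{-1}.$$

Partition $I$ into intervals $B$ with lengths in $[l,2l]$. Those within distance $L/l$ of $I^c$ contribute at most $C\sqrt W/l$ to $\mathbb E_{\Psi'}\operatorname{Im}g$, by (3.4). For the other intervals,
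$$\sum_B\frac{|B|}{|I|}(1+d(b,B))^{-3/2}\le Cl^2n^{-1/2}\omega_b .$$
Indeed, the left side is at most $Cl/L$ for $b\in I$, and at most $(L/l+d(b,I))^{-3/2}$ otherwise. Lemma 3.1 now gives
$$|\mathbb E_{\Psi'}\operatorname{Im}g-\operatorname{Im}\mu|\le\beta:=Cl^{-1/4}.$$

Iterating in $k$, we get $\mathbb E_{\Psi_y}(\operatorname{Im}g)^{\pm k}\le(\operatorname{Im}\mu\pm\beta)^{\pm k}$. The lower sign is needed only when $\operatorname{Im}\mu>\beta$. Since $\operatorname{Im}\mu\le C\sqrt W$, Markov's inequality and (5.1) give
$$\mathbb P_\Psi\big(|\operatorname{Im}(g-\mu)(\zeta)|>2\beta\big)\le\exp(-n^{1/5}).$$

Take a union bound over dyadic $y$ and over a net of $n$ points in each disc, using (3.1) between net points. The gradient estimate gives $y|(g-\mu)'(\mathrm iy)|\le C\min(Ly,L)^{-1/96}$. Integrating downwards from $y=L$ proves the lemma. ∎

### 5.2. A one-sided derivative bound

The next lemma is a relative form of approximate subordination.

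**Lemma 5.3.** Let $H'$ be deterministic and Hermitian. Let $\Delta$ be a Gaussian Hermitian matrix with independent entries and variances $R_{ab}\le\rho$, supported in $I\times I$. Suppose that $\operatorname{Im}z\ge y$ on $I$ and that $\vartheta:=\rho/y^2\le1/2$. Put
$$G=(H'+\Delta-z)^{-1},\qquad u_a=\mathbb EG_{aa},\qquad M=(H'-z-Ru)^{-1}.$$
Then $|u_a-M_{aa}|\le2\vartheta\operatorname{Im}u_a$.

*Proof.* For $\chi\ge0$ supported in $I$, Ward's identity gives
$$|\nabla\operatorname{Tr}\chi G|^2\le\rho\,\|1_IG\chi G1_I\|_{\rm HS}^2\le\vartheta y^{-1}\|\chi\|_\infty\operatorname{Im}\operatorname{Tr}\chi G.\tag{5.3}$$
Let $V_a=\sum_bR_{ab}(G_{bb}-u_b)$. The Poincaré inequality gives $\mathbb E|V_a|^2\le\vartheta^2y\operatorname{Im}(Ru)_a$. Gaussian integration by parts gives $\mathbb EG-M=M\,\mathbb E[VG]$. By Cauchy–Schwarz and Ward's identity,
$$|u_a-M_{aa}|\le\vartheta\sqrt{\operatorname{Im}M_{aa}\operatorname{Im}u_a},$$
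which implies the claim. ∎

Put $K=W^{1/20}$. For a holomorphic function $f:\mathbb C_+\to\mathbb C_+$, consider the inequality
$$\operatorname{Im}\zeta\cdot\operatorname{Re}f'(\zeta)\ge-CK^{-1}\big(1+\operatorname{Im}f(\zeta)\big).\tag{5.4}$$

**Lemma 5.4.** Fix $C_1$. W.h.p., $g$ satisfies (5.4) whenever $\operatorname{Im}\zeta\ge W/(K|I|)$ and $|\zeta|\le W^{C_1}/L$. The function $\mu$ satisfies (5.4) whenever $W/(KN)\le\operatorname{Im}\zeta\le1/K$.

*Proof.* Fix $\zeta$ and let $y=\operatorname{Im}\zeta$. Partition $I$ into intervals $B$ of length comparable to $W/(Ky)$. Write $\tilde H=H'+\Delta$ with independent summands, where $\Delta$ is block diagonal with variances $t/|B|$ and $t=cKy$. This is possible for small $c$. Lemma 5.3 applies with $\vartheta\le CK^2/W$.

Let $u_B=\mathbb E_\Delta g_B$ and $u_I=\mathbb E_\Delta g$. We use the $\ell^2$ norm with weights $|B|/|I|$. Differentiating the conclusion of Lemma 5.3 in $\zeta$, by Cauchy's formula, gives
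$$u'=F(1+tu')+e,\qquad F_{BB'}=|B|^{-1}\!\!\sum_{a\in B,\,b\in B'}\!\!M_{ab}M_{ba},\qquad|e_B|\le\frac{C\vartheta}y\operatorname{Im}u_B .$$
Ward's identity gives $\sum_{B'}t|F_{BB'}|\operatorname{Im}u_{B'}\le(1+2\vartheta)\operatorname{Im}u_B$. Since $|B|F_{BB'}$ is symmetric, Schur's test gives $\|tF\|\le1+2\vartheta$. Using also $|u_B'|\le\operatorname{Im}u_B/y$, we find
$$\|tu'\|^2\le\|1+tu'\|^2+C\vartheta\big(1+K\|\operatorname{Im}u\|\big)^2 .$$
Expanding the first square on the right gives
$$y\operatorname{Re}u_I'\ge-CK^{-1}-CK^3W^{-1}\|\operatorname{Im}u\|^2.\tag{5.5}$$

For $\mu$, take $I=\mathbb Z_N$ and average (5.5). By (3.5), $\mathbb E\|\operatorname{Im}u\|^2\le C\sqrt W\operatorname{Im}\mu$. This proves (5.4) for $\mu$.

For $g$, (3.5) and (5.1) give $\operatorname{Im}g_B\le C\sqrt W$ w.h.p. By (5.3), $\sqrt{\operatorname{Im}g_B}$ is $CK^{3/2}/W$-Lipschitz in the Gaussian coordinates of $\Delta$. Pisier's inequality with $p=W^{1.1}$ and Cauchy's formula then give
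$$\|g_B-u_B\|_{L^p(\Delta)}+y\|g_B'-u_B'\|_{L^p(\Delta)}\le CW^{-3/8}(1+\operatorname{Im}u_B).$$
So the same bound holds pointwise outside an event of conditional probability $2e^{-p}$.

For $y'=W^C/L$ with $C$ large, $\log\Psi_{y'}$ is $1$-Lipschitz in the same coordinates. Hence $\mathbb E_\Delta\Psi_{y'}^2\le C(\mathbb E_\Delta\Psi_{y'})^2$. By Cauchy–Schwarz and (5.1), the exceptional event has $\mathbb P_\Psi$-probability at most $e^{CW\log W-p/2}$.

Thus (5.5) implies (5.4) w.h.p. at the given $\zeta$. A net of $W^C$ points, together with (3.1) and Cauchy's estimates, makes it uniform. ∎

**Lemma 5.5.** Let $y_0\le y_1\le W^{C_1}y_0$. Suppose that $f$ satisfies (5.4) for $\operatorname{Im}\zeta\ge y_0/2$ and $|\zeta|\le2y_1$. If $|f(\mathrm iy_1)|\le2$ and $y_1|f'(\mathrm iy_1)|\le K^{-1/2}$, then
$$|f(\mathrm iy)-f(\mathrm iy_1)|\le K^{-1/3}\qquad(y_0\le y\le y_1).$$

*Proof.* Suppose that $|f(\mathrm iY)|\le3$ for some $Y\in[y_0,y_1]$. Put $y=\max(YK^{-1/4},y_0/2)$. On the disc $|\zeta-\mathrm iY|<Y-y$, Harnack's inequality gives $\operatorname{Im}f\le CK^{1/4}$. So $f'+CK^{-1/2}/Y$ has nonnegative real part there. Carathéodory's inequality gives
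$$s|f'(\mathrm is)|\le C\big(Y|f'(\mathrm iY)|+K^{-1/2}\big)\qquad(2y\le s\le Y).$$
Starting from $Y=y_1$, we reach $y_0$ in a bounded number of such steps. The total variation of $f$ is at most $CK^{-1/2}\log W$, which also preserves the condition $|f|\le3$. ∎

### 5.3. Proof of Proposition 5.1

We first identify $\mu$. Let $m_{\rm sc}$ be the Stieltjes transform of the semicircle law, evaluated at $E+\zeta$. Suppose that $y=\operatorname{Im}\zeta\ge1/(4K)$ and $|\zeta|\le2$. Apply Lemma 5.3 with $H'=0$ and $R=S$. Then $M=-(E+\zeta+\mu)^{-1}$, and
$$|M|^2\le1+2\vartheta,\qquad M-m_{\rm sc}=Mm_{\rm sc}(\mu-m_{\rm sc}),\qquad|m_{\rm sc}|\le1-cy .$$
Therefore $|\mu-m_{\rm sc}|\le C/(Wy^3)$.

Use Lemmas 5.4 and 5.5 between the heights $1/(2K)$ and $W^{-25}$, and (5.2) below that. We obtain
$$|\mu(\mathrm iy)-m|\le CK^{-1/3}\qquad(1/N\le y\le1/(2K)).$$
Also $|\mu(\mathrm iy)|\le C$ for all $y\ge1/N$.

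Now replace $z$ by $z-\mathrm iy_01_I$, with $y_0=W/(4AL)$. This only doubles $A$. Lemma 5.2 and (5.2) verify the initial conditions of Lemma 5.5 at $y_1=W^C/L$. Lemmas 5.2, 5.4 and 5.5 then prove the two high probability bounds.

Finally, (3.1) gives $|g(0)|\le C(1+Ly)|g(\mathrm iy)|$. By Lemma 5.2, $\mathbb P_\Psi(|g(0)|>Cn)\le\exp(-n^{1/6})$ for $W^C\le n\le L$. Since $|g(0)|\le L$ always, the moment bound follows. ∎

## 6. Proof of Theorem 2.3

Fix $|E|\le E_0$ and write $m=m_1+\mathrm im_2$. We choose, in this order, small constants $\delta$ and $\varepsilon_0$, and a large constant $\Lambda=e^{n\delta}$ with $n\in\mathbb N$. Constants $c_*,C_*$ do not depend on $\Lambda$. Terms $o(\cdot)$ refer to $W\to\infty$, uniformly in $N$ and $E$.

### 6.1. Decomposition into scales

Let $r_0=W^C$, and put $r_i=r_0\Lambda^i$ and $U_i=\{|a|<r_i\}$. The index runs up to the last $i_1$ with $r_{i_1}\le N/4$. For $i\ge1$, partition $U_i$ into *cells*: the central cell $U_{i-1}$, and
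$$B_j^\pm=\pm\big[r_{i-1}e^{(j-1)\delta},\,r_{i-1}e^{j\delta}\big)\cap\mathbb Z,\qquad1\le j\le n .$$
For a union of cells $J$, let $d_J$ be the length of the smallest subinterval of $U_i$ containing it. Put $w_J=\sqrt{\alpha_J}\,1_J$ for the following blocks.

- *Main blocks* are the sets $B_j^\pm\cup B_{j+k}^\pm$, for all four choices of signs and $3\le k\le\delta^{-3/2}$. Here $\alpha_J=(1-\varepsilon)\mathfrak b/d_J^2$.
- *Auxiliary blocks* are single cells, unions of two adjacent cells, and the sets $B_j^+\cup B_j^-$. Here $\alpha_J=\varepsilon_0W/d_J^2$.

Let $\Delta_i$ be the resulting matrix of Section 3.3, and let $R_i$ be its variance profile. Then $\sum_iR_i\le(1-\varepsilon/2)S$. Indeed, two distinct cells share at most one main block. Within a cell $B$, the main blocks contribute at most $0.6\,\mathfrak b/|B|^2$ for small $\delta$, because $2\sum_{k\ge4}k^{-2}<0.6$. The auxiliary blocks contribute at most $C\varepsilon_0S$.

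We may therefore write $H=H_0+\sum_i\Delta_i$ with independent summands. Put $\eta=m_2\varepsilon_0W/N$ and
$$H_i=H_0+\sum_{i'\le i}\Delta_{i'},\qquad z_i=E+\mathrm i\eta+m\sum_{i'>i}R_{i'}1,\qquad v_i=\operatorname{Im}(H_i-z_i)^{-1}_{00}.$$

Define
$$c_k=(e^\delta-1)^2e^{k\delta}\Big[(e^{(k+1)\delta}-1)^{-2}+(e^{(k+1)\delta}+e^\delta)^{-2}\Big],$$
$$\mathcal J(\tau)=\frac{4(1-\varepsilon)m_2^2\mathfrak b}\delta\sum_{3\le k\le\delta^{-3/2}}c_k(\cosh\tau k\delta-1),\qquad q=\mathcal J'(\tau)\asymp W .$$
As $\delta\to0$ with $k\delta\to s$, we have $c_k/\delta^2\to\cosh s/\sinh^2s$. Moreover,
$$\int_0^\infty(\cosh\tau s-1)\frac{\cosh s}{\sinh^2s}\,\mathrm ds=\tau\int_0^\infty\frac{\sinh\tau s}{\sinh s}\,\mathrm ds=\frac{\pi\tau}2\tan\frac{\pi\tau}2 .$$
By Fatou's lemma, $\mathcal J(\tau)\ge(1-2\varepsilon)\mathcal I_E(\tau)$ for small $\delta$.

**Proposition 6.1.** $\ \mathbb Ev_i^q\le e^{C_*W}\Lambda^{q\tau-\mathcal J(\tau)}\,\mathbb Ev_{i-1}^q$.

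*Proof of Theorem 2.3.* Since $v_0\le W^C$, iteration gives
$$\mathbb Ev_{i_1}^q\le W^{Cq}N^{q\tau-\mathcal J(\tau)+C_*W/\log\Lambda}.$$
If $|\lambda_k-E|\le\eta$, then $|\psi_k(0)|^2\le2\eta v_{i_1}$. Apply Markov's inequality and a union bound over $O(N^2)$ pairs of sites and energies. For large $\Lambda$ and $W$, and $N\ge W^C$, the probability in the theorem is at most $N^{-(1-3\varepsilon)\mathcal I_{E_0}(\tau)}$. It remains to rename $\varepsilon$. ∎

### 6.2. Proof of Proposition 6.1

Write $U=U_i$, $L=|U|$, $R=R_i$, $\mathsf A=H_{i-1}-\operatorname{Re}z_i$ and $\gamma=\operatorname{Im}z_i$. On $U$, the function $\gamma$ is a constant $\gamma_0$ with
$$1\le\gamma_0L/(m_2\varepsilon_0W)\le4 .$$
Proposition 5.1 applies to $U$ and to each cell, with $A$ depending on our constants. By *step functions* we mean functions supported in $U$ and constant on cells.

**Step 1: randomizing the variances.** Multiply the variance of each single-cell block $B$ by $\theta_B\in[1-W^{-C_1},1]$. Let $v$ be the resulting value of $v_i$, and put $\Psi=v^q$. Gaussian interpolation, Ward's identity and Proposition 5.1 give
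$$|\partial_{\theta_B}\log\mathbb Ev^q|\le q\alpha_B|B|\gamma_0^{-1}\,\mathbb E_\Psi|g_B|+q^2\alpha_B\gamma_0^{-2}\le W^C .$$
For large $C_1$, it follows that $\mathbb Ev_i^q\le2\mathbb Ev^q$. We take the $\theta_B$ independent and uniform, and write $\mathbb E'$ for the average over $\theta$ and $\Delta_i$.

**Step 2: good events.** Let $\mathcal E'$ be the event that the resolvent defining $v$ satisfies $m_2/2\le\operatorname{Im}g_B\le2$ for every cell. For step functions $\omega$ with $\operatorname{Im}\omega\ge0$, put
$$\mathcal D(\omega)=\log\big(|\det(\mathsf A-\mathrm i\gamma-\omega)|/\mathcal Z_0\big),\qquad\mathcal Z_0=|\det(\mathsf A-\mathrm i\gamma)| .$$
Let $\mathcal E$ be the event, determined by $H_{i-1}$, that the following two bounds hold:
$$\mathcal D(\omega)=-\operatorname{Re}(m\operatorname{Tr}\omega)+o(W)\qquad\text{if }|\omega|\le W\log^2W/L,\tag{6.1}$$
$$|\mathcal D(\omega)|\le C'Ly\log(Ly/W)\qquad\text{if }\operatorname{Im}\omega=y1_U,\ |\omega|\le Cy,\ y\ge2W/L.\tag{6.2}$$

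Both events hold w.h.p. For (6.1), apply Proposition 5.1 on a net of $W^C$ step functions, use (3.1), and integrate. For (6.2), the proposition with $I=U$ bounds each $\operatorname{Im}g_B$ along the path $\omega=\mathrm iy1_U$. Integrating (3.1) first vertically and then horizontally gives $|g_B|\le C\log(Ly/W)$, and one more integration gives (6.2).

Consequently $\mathbb Ev_i^q\le4\mathbb E[v^q1_{\mathcal E\cap\mathcal E'}]$. From now on we fix $H_{i-1}\in\mathcal E$.

**Step 3: the positive moment.** Let $p=\lceil\log W\rceil$ and $q'=q(1+2/p)$. By Hölder's inequality,
$$\big(\mathbb E'[v^q1_{\mathcal E'}]\big)^{q'/q}\le\mathbb E'\big[(\mathcal Z_0/\mathcal Z)^2v^{q'}1_{\mathcal E'}\big]\cdot\big(\mathbb E'(\mathcal Z/\mathcal Z_0)^p\big)^{2/p}.\tag{6.3}$$
Put $x^*_J=-m_1\operatorname{Tr}w_J$ and $\mathcal R=\sum_{a,b}R_{ab}=\sum_J(\operatorname{Tr}w_J)^2$. For all $\Gamma\ge0$,
$$\mathcal D(-x^*\cdot w+\mathrm i\Gamma\cdot w)\le-|x^*|^2+m_2\sum_J\Gamma_J\operatorname{Tr}w_J+o(W+|\Gamma|^2).$$
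This follows from (6.1) if $|\Gamma|\le\sqrt W\log W$, and otherwise from monotonicity and (6.2). Lemma 3.3(c) and Gaussian concentration for $\Gamma$ give
$$\big(\mathbb E'(\mathcal Z/\mathcal Z_0)^p\big)^{2/p}\le\exp\big((m_2^2-m_1^2)\mathcal R+o(W)\big).\tag{6.4}$$

**Step 4: the negative moment.** To a vector $\phi$, associate the step function $f_B=\|1_B\phi\|^2/(m_2|B|)$. On $\mathcal E'$, for a large constant $T$,
$$q'!\,v^{q'}\le2\,\nu\big(|\phi_0|^{2q'}1_{1/T\le f\le T}\big).\tag{6.5}$$
To see this, write $\phi$ as $\phi_0$ times a fixed vector, plus an independent Gaussian vector $\phi'$. Tilting by $|\phi_0|^{2q'}$ affects only the first part. Its mean squared norm on $B$ is then at most $(q'+1)/\gamma_0=O(L)$. The covariance of $1_B\phi'$ has trace of order $L$ and norm at most $1/\gamma_0=O(L/W)$. Markov's inequality gives the upper restriction on $f$. Anderson's inequality for shifted balls and Chebyshev's inequality give the lower one.

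We apply Lemma 3.3(b) to (6.5). On this range of $f$ we have $\Pi\le C$. Up to a bounded factor in the density of $x$, we may ignore the dependence of $x\cdot w$ on $\theta$.

For fixed $\phi$, the values of $\log\mathsf D(\phi)$ on the cells have joint density at most $W^C$, as functions of $\theta$. We dominate their law by $W^C$ times Lebesgue measure and interchange the integrations. We also cover the range of $f$ by $W^C$ boxes of side $1/W$.

At the cost of a factor $W^C$, it thus suffices to treat one box, with center $f$, and a matrix $\mathsf D$ that does not depend on $\phi$. On $U$ this matrix satisfies
$$\mathsf D=(1+O(1/W))(\gamma_0+m_2Rf),$$
and off $U$ it equals $\gamma$. For any $\mathsf Q$ equal to $\gamma$ off $U$, (3.8) and Lemma 3.3(a) bound the integrand in $x$ by
$$\Sigma_{00}^{q'}\exp\Big(-|x|^2+\sup_{\rm box}\phi^*(\mathsf Q-\gamma)\phi-2\mathcal D\big(-x\cdot w+\mathrm i\sqrt{\mathsf D\mathsf Q}-\mathrm i\gamma\big)\Big).\tag{6.6}$$
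Here $\Sigma$ is formed with $\mathsf A+x\cdot w$.

*The range $|x|\le\sqrt W\log W$.* Take $\mathsf Q=\mathsf D/f^2$ on $U$. Let $\gamma'=\operatorname{Im}z_{i-1}=\gamma+m_2R1$, and let $f_+=\max(1,\max f)$. The single-cell blocks ensure that
$$\sqrt{\mathsf D\mathsf Q}\ge\gamma,\qquad\mathsf D\le2f_+\gamma',\qquad\mathsf Q\ge c_*\gamma'/f_+ .$$
Hence $\Sigma\le C_*f_+\operatorname{Im}(\mathsf A+x\cdot w-\mathrm i\gamma')^{-1}$. We also have $\mathsf A+x^*\cdot w-\mathrm i\gamma'=H_{i-1}-z_{i-1}$ and $R_{aa}\le C_*\gamma_a'^2/W$. So (3.1) gives
$$\Sigma_{00}\le C_*f_+\exp\big(C_*|x-x^*|/\sqrt W\big)\,v_{i-1}.\tag{6.7}$$
By (6.1), the exponent in (6.6) equals
$$m_1^2\mathcal R-|x-x^*|^2-m_2^2\sum_{a\in U}\frac{(Rf)_a}{f_a}-m_2\gamma_0\sum_{a\in U}\Big(f_a+\frac1{f_a}-2\Big)+o(W).$$

*The range $|x|>\sqrt W\log W$.* Take $\mathsf Q=y^2/\mathsf D$ on $U$, with $y=c|x|\sqrt W/L$. For small $c$, the supremum in (6.6) is at most $|x|^2/4$. By (6.2), the determinant term is $o(|x|^2)$. The bound (6.7) still holds. This range therefore contributes at most $e^{-cW\log^2W}v_{i-1}^{q'}$.

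Integrate over $x$ and use (6.3) and (6.4). With $u=\log f$ and $u_+=\log f_+$, we obtain
$$\mathbb E'[v^q1_{\mathcal E'}]\le v_{i-1}^q\exp\Big(C_*W+\sup_u\big[qu_+-\mathcal A(u)\big]\Big),\tag{6.8}$$
where, with $h(x)=\cosh x-1$,
$$\mathcal A(u)=m_2^2\sum_{a,b}R_{ab}\,h(u_a-u_b)+2m_2\gamma_0\sum_{a\in U}h(u_a).$$

**Step 5: the variational problem.** Let $\bar u_j$ be the average of the values of $u$ on $B_j^+$ and $B_j^-$. Let $M$ be the maximum of $|u_{B_n^+}|$ and the oscillations of $u$ on auxiliary blocks. In (6.8), $u$ ranges over a fixed compact set, so rounding the cell lengths costs $o(W)$. By convexity,
$$\mathcal A(u)\ge c_*Wh(M)+4(1-\varepsilon)m_2^2\mathfrak b\sum_{j,k}c_k\,h(\bar u_j-\bar u_{j+k})-o(W).$$

Choose $j_0$ so that $u$ attains its maximum on $B_{j_0}^+\cup B_{j_0}^-$. Take $j_0=1$ if the maximum is on the central cell, and $j_0=n$ if $u_+=0$. For $k\le\delta^{-3/2}$, telescoping gives
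$$\sum_{j=j_0}^{n-k}(\bar u_j-\bar u_{j+k})\ge k(u_+-C_*M).$$
This also holds when the sum is empty, since then $u_+\le C_*M$.

Keep only the terms with $j\ge j_0$, and bound $h$ below by its tangent line at $\tau k\delta$. This line has a negative intercept, and there are at most $n$ values of $j$. The definition of $q$ therefore gives
$$\mathcal A(u)\ge c_*Wh(M)+q(u_+-C_*M)-n\delta\big(q\tau-\mathcal J(\tau)\big)-o(W).$$
Thus
$$qu_+-\mathcal A(u)\le\big(q\tau-\mathcal J(\tau)\big)\log\Lambda+C_*W .$$
Substituting this into (6.8) and averaging over $H_{i-1}$ proves the proposition. ∎
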